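\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{tikz}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Everywhere unbalanced point sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kupitz's problem asks whether every finite set of points in the plane determines a line that splits the remaining points evenly, up to an absolute constant. We show that the answer is no. For every large $n$, we construct $n$ points in the real plane such that each straight line through two of them has at least $c\log\log n$ more points on one side than on the other. This matches an upper bound of Pinchasi up to the constant $c$ and proves a conjecture of Conlon and Lim, who obtained the same bound for pseudolines.
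\end{abstract}

\section{Introduction}

How evenly can a finite planar set be split by a line through two of its points? Define the \emph{imbalance} of a line to be the absolute difference between the numbers of points in its two open half-planes, and call a set of at least two points \emph{$k$-unbalanced} if every line through two of its points has imbalance at least $k$. The problem of whether such sets exist for every $k$ goes back to Kupitz~\cite{K79} and is among those collected by Brass, Moser and Pach~\cite{BMP05}.

Kupitz expected that there would be no $2$-unbalanced sets, but Alon~\cite{Al02} found examples. Examples of odd size were later given by Conlon and Lim~\cite{CL25} and by Subercaseaux, Mackey, Qian and Heule~\cite{SMQH25}. To our knowledge, no $3$-unbalanced set has been found before now. The best result in the other direction is due to Pinchasi~\cite{P03}.

\begin{thm}[Pinchasi]\label{thm:Pin}
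There is a constant $C$ such that, for all large $n$, any $n$ points in the plane determine a line of imbalance at most $C\log\log n$.
\end{thm}

Pinchasi's proof also works for generalised configurations, in which pairs of points are joined by the members of a pseudoline arrangement. Conlon and Lim~\cite{CL25} showed that it gives the right order of magnitude in that setting.

\begin{thm}[Conlon--Lim]\label{thm:CL}
There is a constant $c>0$ such that, for all large $n$, some generalised configuration of $n$ points has imbalance at least $c\log\log n$ on each of its pseudolines.
\end{thm}

They conjectured that the imbalance can also be made unbounded with straight lines and suggested that the same rate might be attainable. We prove both statements.

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that, for all large $n$, there is a set of $n$ points in $\RR^2$ for which every straight line through at least two of the points has imbalance at least $c\log\log n$.
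\end{thm}

This answers Kupitz's question, contains Theorem~\ref{thm:CL} and, by Theorem~\ref{thm:Pin}, is sharp apart from the value of $c$.

We will work in the dual plane, where the point $(a,b)$ becomes the line $y=ax+b$. A finite set $\cL$ of non-vertical lines is dual to a $k$-unbalanced set precisely when the following two conditions hold, in which case we also call $\cL$ \emph{$k$-unbalanced}.
\begin{itemize}
\item If a point lies on at least two lines of $\cL$, then the numbers of lines passing strictly above it and strictly below it differ by at least $k$.
\item If a slope is shared by at least two lines of $\cL$, then the numbers of lines of larger slope and of smaller slope differ by at least $k$.
\end{itemize}

\begin{thm}\label{thm:dual}
For each $k\geq 2$, there is an integer $n_k\leq 2^{O(k2^{7k})}$ such that a $k$-unbalanced set of $n_k+2j$ lines exists for every integer $j\geq0$.
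\end{thm}

If $n\geq n_k$, this gives a $k$-unbalanced set of either $n$ or $n+1$ points. Deleting a point changes each imbalance by at most one, so Theorem~\ref{thm:main} follows.

To prove Theorem~\ref{thm:dual}, we draw the $k$ middle levels of the arrangement first. They form a band, which lines may cross only at certain pinch points that we call joints. Making a joint takes about $2^k$ new lines, and these in turn need joints at which to cross. The heart of the proof is a piece of band that supplies many more joints than its lines require elsewhere. It comes from a family of secants of a parabola with few endpoints and few slopes.

Our configuration is not obtained by stretching that of Conlon and Lim, but we owe the overall plan to their paper: protect a central window, run a recursion of depth $2^{O(k)}$ to build up a surplus and then spend that surplus to close up the construction. The nests of Section~\ref{sec:bands} play the role of their Shifting Lemma. The same dyadic pattern of chords was used for a different problem by Halperin, Har-Peled, Mehlhorn, Oh and Sharir~\cite{HHMOS20}, while the use of small, flattened copies is familiar from constructions with many halving lines, such as T\'oth's~\cite{T01}. The proof does not rely on any earlier result.

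\section{Bands, caps and gates}\label{sec:bands}

From now on, $k\geq2$ is fixed and $T=2^k$. We identify a non-vertical line with the affine function of which it is the graph.

\begin{defn}
A \emph{band} $B$ is a sequence $f_1\leq\dots\leq f_k$ of continuous piecewise linear functions on $\RR$, each with finitely many pieces and at least two. Its \emph{vertices} are the points where the graphs bend and its \emph{edges} are the maximal segments and rays in the graphs, with edges of different functions regarded as different. We require that if two edges meet, then they do so at a common endpoint and are not collinear.

A \emph{joint} is a vertex common to all $k$ graphs. The \emph{lines of $B$} are the lines containing its edges. We write $[B]=\{(x,y):f_1(x)\leq y\leq f_k(x)\}$.
\end{defn}

\begin{defn}
A line $\ell$ \emph{respects} $B$ if every point of $\ell\cap[B]$ is a joint or lies on an edge contained in $\ell$. A band is \emph{clean} if it is respected by all of its lines.
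\end{defn}

Our first lemma reduces the problem to finding a clean band that closes up at infinity.

\begin{lem}[Balancing]\label{lem:balance}
Let $B$ be a clean band with $E$ edges and at least one joint. Suppose that there are $k$ lines of distinct slopes, each containing a left ray and a right ray of $B$, and that no other line of $B$ is parallel to any of them. Then there is $n\leq E+E^2$ such that a $k$-unbalanced set of $n+2j$ lines exists for every $j\geq0$.
\end{lem}

\begin{proof}
Start with the set $\cL$ of lines of $B$. For all but finitely many $x$, exactly $k$ of these take a value in $[f_1(x),f_k(x)]$ at $x$. For such $x$, let $\beta(x)$ count the lines passing below $f_1(x)$. If $f_1(x_0)<f_k(x_0)$, pick $y$ between these values so that $(x_0,y)$ is on no line. For $x$ close to $x_0$, both the number of lines below $(x,y)$ and the number of $i$ with $f_i(x)<y$ are constant. Hence, $\beta$ can jump only at joints.

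A line through a joint whose slope is larger in absolute value than that of every edge meets $[B]$ nowhere else. Adding it to $\cL$ changes the jump at that joint by $-1$ or $1$, according to whether its slope is positive or negative. By adding at most $E$ such lines at each joint, we can make $\beta$ constant. It stays constant if we add $j$ further pairs of such lines through one joint, each pair having slopes of opposite signs. All lines of the resulting set $\cL$ respect $B$.

Call the $k$ lines in the statement special. The lines below the band far to the left are those whose slope exceeds every special slope, and these are also the lines above the band far to the right. Therefore, $|\cL|=2\beta+k$, with $\beta$ slopes above the special slopes and $\beta$ below them, counted with multiplicity. A repeated slope is not special, so it has at least $\beta+k$ slopes on one side and at most $\beta$ on the other.

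Now suppose that a point $z$ lies on $r\geq2$ lines, with $p$ lines below it and $q$ above it, where $|p-q|\leq k-1$. Rank the lines from bottom to top, so that the band occupies ranks $\beta+1,\dots,\beta+k$. As we pass $z$, ranks $p+1,\dots,p+r$ are reversed about their midpoint
\[
s=p+\frac{r+1}{2}=\beta+\frac{k+1}{2}+\frac{p-q}{2}\in[\beta+1,\beta+k].
\]
The line of rank $\lfloor s\rfloor$ just before $z$ has rank $\lceil s\rceil$ just after $z$, so it runs along the band on both sides. Since collinear edges do not meet, $z$ is interior to an edge. It is therefore not a joint and lies on no other edge, contradicting the fact that a second line through $z$ respects $B$.
\end{proof}

We now describe the simplest clean bands.

\begin{defn}
A \emph{nest} is a chain $X_1\subset\dots\subset X_k$ of finite sets of points with distinct $x$-coordinates, where $|X_1|\geq2$ and, in left-to-right order, $X_{i+1}$ is obtained from $X_i$ by adding one point between each two consecutive points and one beyond each end. A \emph{chord} of the nest is a segment joining consecutive points of some $X_i$.
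\end{defn}

If we list $X_k$ from left to right as $z_1,\dots,z_{N-1}$, then $N=(|X_1|+1)T/2$ and $X_i$ consists of those $z_a$ with $2^{k-i}\mid a$. We give the chord $z_az_b$ the \emph{label} $a+b$. The chords of $X_i$ are labelled by distinct odd multiples of $2^{k-i}$, so all labels are distinct and there are fewer than $2N=(|X_1|+1)T$ chords.

\begin{defn}
A \emph{ladder} is a sequence of lines $\ell_1,\dots,\ell_k$. It is \emph{ordered} on an interval if $\ell_1<\dots<\ell_k$ there. A \emph{parallel ladder} consists of $k$ parallel lines listed from bottom to top.
\end{defn}

\begin{lem}[Caps]\label{lem:cap}
Take a nest in strictly concave position and let $p_i$ and $q_i$ be the first and last points of $X_i$. Let $(\ell_i)$ be a ladder with $p_i\in\ell_i$, ordered to the left of $p_1$, whose slopes are larger than those of all chords. Let $(\ell_i')$ be a ladder with $q_i\in\ell'_i$, ordered to the right of $q_1$, whose slopes are smaller than those of all chords. Let $f_i$ follow $\ell_i$, then the chords of $X_i$ and then $\ell_i'$. Then $(f_1,\dots,f_k)$ is a clean band whose joints are the points of $X_1$.
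\end{lem}

\begin{proof}
Each $f_i$ is concave and bends exactly at the points of $X_i$. Away from these points, we have $f_i<f_{i+1}$. Indeed, this follows from strict concavity between $p_i$ and $q_i$ and from the ordering of the ladders elsewhere. So edges meet only at common endpoints. The whole band lies in the convex region under $f_k$ and every vertex is an extreme point of this region. Consequently, the line containing an edge meets the region only in that edge, which gives the remaining requirements.
\end{proof}

We call such a band a \emph{cap} and its reflection in a horizontal line a \emph{cup}. Note that if the $\ell_i$ are parallel, then their ordering follows from the condition on their slope, and likewise for the $\ell_i'$.

The next operation joins several bands together along a concave curve. Let $g:\RR\to\RR$ be strictly concave with bounded slopes. We call its graph the \emph{roof} and write $R$ for the closed region under it.

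\begin{defn}
A \emph{pit} is a clean band $P=(f_1,\dots,f_k)$ with at least one joint such that all its vertices are strictly below the roof, all its rays cross the roof and each $f_i$ is convex before the first joint and after the last. Its \emph{mouth} is the interval $\{x:f_1(x)\leq g(x)\}$ and its \emph{body} is $[P]\cap R$.

A \emph{left end} is a ladder $(\ell_i)$ whose slopes exceed the supremum of the slopes of $g$ and which is ordered on the half-line $\{x:\ell_1(x)\leq g(x)\}$. This half-line is its \emph{mouth} and $\{(x,y)\in R:\ell_1(x)\leq y\leq\ell_k(x)\}$ is its \emph{body}. A \emph{right end} is defined symmetrically.
\end{defn}

\begin{lem}[Roofing]\label{lem:roof}
Suppose that a left end, a right end and finitely many pits have pairwise disjoint mouths. Suppose also that a line of any one of them meets the body of any other only in joints of the latter, where ends have no joints. Let $e$ be the number of points in which these lines meet the roof, not counting points over the interior of a mouth. Then there is a clean band $B$ with $[B]\subset R$ such that:
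\begin{enumerate}
\item the edges of $B$ are the parts in $R$ of the edges of the pits and of the lines of the ends, together with at most $2Te$ chords of the roof,
\item the $i$th function of $B$ agrees with the $i$th function of each pit or end wherever the latter is below the roof,
\item each function of $B$ is concave before the first joint and after the last.
\end{enumerate}
\end{lem}

\begin{proof}
Consider two consecutive mouths. Let $p_i$ be the point where the $i$th graph belonging to the first leaves $R$ and $q_i$ the point where the $i$th graph belonging to the second enters $R$. These are distinct points, occurring along the roof in the order $p_k,\dots,p_1,q_1,\dots,q_k$. Let $X_1$ consist of those of the $e$ counted points that lie between $p_1$ and $q_1$, inclusive. Extend $X_1$ to a nest on the roof in which $X_i$ begins at $p_i$ and finishes at $q_i$, and join the two $i$th graphs by the chords of $X_i$. This uses at most $2T|X_1|$ chords. Doing the same for all consecutive mouths defines functions $f_1,\dots,f_k$ satisfying (1), (2) and (3).

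Between $p_{i+1}$ and $p_i$, the function $f_i$ is convex, starts strictly below $p_{i+1}$ and finishes at $p_i$. It therefore lies strictly below the chord $p_{i+1}p_i$, except at $p_i$. The same holds between $q_i$ and $q_{i+1}$, while between $p_i$ and $q_i$ we have $f_i<f_{i+1}$ away from $X_i$. Since every new vertex is an extreme point of $R$, no two edges at such a vertex are collinear. Thus, we have a band $B$.

The line of a new chord meets $R$ only in that chord, so it respects $B$. Let $\ell$ be any other line of $B$. Over a mouth, $[B]$ is contained in the corresponding body, so there $\ell$ meets $[B]$ only in joints and in edges contained in $\ell$. The rest of $[B]$ is covered by the convex regions cut off from $R$ by the chords of the sets $X_1$. By the choice of $X_1$, the line $\ell$ misses the open arc of the roof bounding any such region. Hence, it either contains the chord or meets the region only in endpoints of the chord, which are joints.
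\end{proof}

As a first application, we show how to place joints at prescribed collinear points.

\begin{lem}[Gates]\label{lem:gate}
Let $\lambda$ be a line of slope $s$ and let $\Lambda$ and $\Lambda'$ be parallel ladders of slope less than $s$ and greater than $s$, respectively. Let $P$ be a set of $n\geq1$ points of $\lambda$, lying to the right of its crossings with $\Lambda$ and to the left of its crossings with $\Lambda'$. Then, for every $\eta>0$, there is a clean band $G$ with at most $30T^2n$ edges such that:
\begin{enumerate}
\item the left rays of $G$ lie on $\Lambda$, its right rays lie on $\Lambda'$ and its functions are convex before the first joint and after the last,
\item every vertex is within distance $\eta$ of the segment of $\lambda$ spanned by the $2k$ crossings,
\item the slope of each bounded edge is within $\eta$ of $s$ or exceeds $1/\eta$ in absolute value,
\item each $z\in P$ is a joint and, if a line through $z$ has slope at most $s-\eta$, then any other point it shares with $[G]$ lies to the left of $z$ in the strip spanned by $\Lambda$.
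\end{enumerate}
\end{lem}

\begin{proof}
Apply the map $(x,y)\mapsto(x,\lambda(x)-y)$, which turns the picture upside down. Now $\lambda$ is the $x$-axis, $\Lambda$ has positive slope and $\Lambda'$ has negative slope. Choose an interval $[a,b]$ of the axis that contains $P$ in its interior and avoids the ladders, and choose $\gamma>0$ smaller than the distance between any two points of $P$. Take a roof $g$ with $0<g<\gamma/2$ on $P$ and $g(a),g(b)<-3T(b-a)$.

The points $(j,j^2)$, for integers $j$ with $|j|<T$, form a nest in which $X_1$ has three points, the middle one being the origin. The slope of each chord is a non-zero integer of absolute value less than $2T$. For each $z\in P$, take a small homothetic copy of this nest with the origin moved to $z$. If the copies are small enough, then they are strictly below the roof and have disjoint projections to $(a,b)$. Moreover, the line of any chord is above the roof at $a$ and $b$, and therefore outside $[a,b]$. Over a neighbourhood of any other copy, it is at height more than $2\gamma/3$ in absolute value, so it passes either above the roof or below that copy.

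Multiply the $y$-coordinates of the roof and the nests by a small $\tau>0$, leaving the ladders fixed. The ladders become a left end and a right end whose mouths avoid $[a,b]$. Now complete each nest to a cup using two parallel ladders, so steep that the mouths are disjoint and that the lines of these ladders miss all other bodies. Lemma~\ref{lem:roof} then gives a clean band $G$. The pits and ends have at most $(4T+2k)n+2k\leq6Tn$ edges in total, so $e\leq12Tn$ and $G$ has at most $30T^2n$ edges. Properties (1), (2) and (3) hold once we undo the initial map, provided $\tau$ is small and the new ladders are steep enough.

For (4), consider a line through $z$ whose slope in the present coordinates is at least $\eta$. Between the first and last joints of the cup at $z$, all functions of $G$ pass through $z$ and have slopes tending to $0$ with $\tau$, so there the line meets $[G]$ only at $z$. Outside this interval, the distance from the line to the axis is bounded below independently of $\tau$. For small $\tau$, the line is therefore above the roof on the right and below all bounded edges on the left. So it can meet $[G]$ again only where the lowest function follows its left ray, and this part of $[G]$ lies in the strip spanned by $\Lambda$.
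\end{proof}

We call $G$ a \emph{gate} at $P$.

\section{The recursive step}

For a pair $c=(u,v)$ of real numbers with $u<v$, the secant of the parabola $y=-x^2$ through the points over $u$ and $v$ is
\[
\ell_c(x)=-x^2-d_c(x),\qquad\text{where } d_c(x)=(x-u)(v-x).
\]
Its slope is $-(u+v)$. We will find many secants with few endpoints and few slopes, each of which can be seen by looking straight down from some point of the parabola.

\begin{defn}
A \emph{secant system} consists of a finite set $U\subset\RR$, a finite set $\cC$ of pairs $c=(u,v)$ with $u\in U$, $v\notin U$ and $u<v$, and a number $0<\theta_c<v-u$ for each such pair. Writing $x_c=u+\theta_c$ and
\[
V=\{v:(u,v)\in\cC\},\qquad W=\{u+v:(u,v)\in\cC\},
\]
we require the following for each $c=(u,v)\in\cC$ and every other $c'=(u',v')\in\cC$:
\begin{enumerate}
\item[(S1)] $x_c\notin U$ and, if $x_c\in[u',v']$, then $d_{c'}(x_c)>d_c(x_c)$,
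\item[(S2)] if $v=v'$ or $u+v=u'+v'$, then $\theta_c=\theta_{c'}$,
\item[(S3)] the interval $[v-\theta_c,v)$ contains no point of $U\cup V$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:secant}
For all integers $K\geq2$ and $r\geq0$, there is a secant system with
\[
|U|=K^{2r},\qquad |\cC|=rK^{2r},\qquad |V|,|W|\leq rK^{2r-1}.
\]
\end{lem}

\begin{proof}
We use induction on $r$, starting with $U=\{0\}$ and $\cC=\emptyset$. Suppose that we have a system for $r$. Increasing affine maps of $\RR$ take secant systems to secant systems, so we may assume that $U\cup V\subset[0,1]$. Write $U=\{s_1<\dots<s_m\}$. Choose $A$ so large that $A-1/A>3K^2$ and $1/A<s_{p+1}-s_p$ for all $p<m$. For $1\leq p\leq m$, set
\[
t_p=A^{2(p-m-1)},\qquad h_p=\frac{1}{At_p},
\]
noting that $0<t_1<\dots<t_m<1$ and $h_p>1$.

For $1\leq i,j\leq K$, let $u_{ij}=Kj-i$ and $v_i=2K^2+i$. The $u_{ij}$ are the integers $0,1,\dots,K^2-1$ in some order. For a small $\eps>0$, take the $K^2$ images of the old system under the maps $x\mapsto u_{ij}+\eps x$. To their union, add the $K^2m$ new pairs
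\[
c_{ijp}=(u_{ij}+\eps s_p,\ v_i+t_p),\qquad\text{with }\theta_{c_{ijp}}=\eps h_p.
\]
These have $Km$ different right endpoints. They also have $Km$ different sums, namely, the numbers $2K^2+Kj+t_p+\eps s_p$. This gives the required sizes, so it remains to check the three conditions when $\eps$ is small.

Pairs in different copies have different right endpoints and different sums, and these are all smaller than those of the new pairs. The right endpoint of a new pair determines $p$, as does its sum. This proves (S2). Condition (S3) is inherited within each copy and holds for the new pairs because $\eps h_p\to0$ while the points $v_i+t_p$ stay fixed.

We turn to (S1). If $c$ belongs to a copy, then $d_c(x_c)$ is of order $\eps^2$ and the intervals of the other copies miss $x_c$. Since $x_c$ is at distance at least a constant multiple of $\eps$ from every left endpoint, a new pair $c'$ whose interval contains $x_c$ has $d_{c'}(x_c)$ at least a constant multiple of $\eps$. So (S1) holds for $c$.

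Finally, let $c=c_{ijp}$. The point $x_c=u_{ij}+\eps(s_p+h_p)$ is just to the right of the copy at $u_{ij}$, so only new pairs can cover it. Those starting in later copies do not cover it, while those starting in earlier copies have $d_{c'}(x_c)$ bounded away from $0$, unlike $c$. This leaves the pairs $c'=c_{ijq}$ with $q\neq p$. With $L=v_i-u_{ij}$, we have $1\leq L+t_q\leq3K^2$ and
\[
\lim_{\eps\to0}\frac{d_{c'}(x_c)-d_c(x_c)}{\eps}=h_p(t_q-t_p)-(s_q-s_p)(L+t_q).
\]
If $q>p$, this is at least $A-1/A-3K^2>0$. If $q<p$, it is at least $s_p-s_q-1/A>0$.
\end{proof}

\section{The full construction}

Let $K=C_0T^7$, where $C_0$ is a large absolute integer constant, and let $Q=K^{2K}$. Taking $r=K$ in Lemma~\ref{lem:secant}, we fix a secant system with $U\cup V\subset[0,1]$ and
\[
|\cC|=KQ,\qquad |U|,|V|,|W|\leq Q.
\]
When we count points or lines, implied constants are absolute and independent of $C_0$. In estimates involving the small parameters $\eps$ and $\delta$, they may depend on everything chosen before that parameter.

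Our band will be assembled from three others. The first, $B_1$, has $K^2Q$ spare joints, but its lines need only $O(KT^4Q)$ further joints at which to cross. These are provided by a gate $B_2$. The lines of $B_2$ cross at the joints of a cap $B_3$, and the lines of $B_3$ cross at the spare joints of $B_1$.

\bigskip
\noindent\textbf{Step 1:} Replacing each secant by a nest.
\medskip

\noindent
Let $N=(K+3)T/2$ and let $\eps>0$ be small. The points
\[
\Big(1+\eps^2j,\ -2+\eps^2\Big(\frac{j^2}{2N}-j\Big)\Big),\qquad 1\leq j\leq N-1,
\]
form a nest in strictly convex position with $|X_1|=K+2$. It has $M=O(KT)$ chords, and the chord with label $l$ has slope $l/(2N)-1$. We may therefore write the lines of the chords as $y=-a_m-b_mx$ for $1\leq m\leq M$, where the $b_m\in(0,1)$ are distinct and independent of $\eps$ and
\[
a_m=2-b_m+O(\eps^2).
\]
In particular, the $a_m$ are distinct and lie in $(1,2)$.

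For $c=(u,v)\in\cC$, let $Z_c$ be the image of this nest under the affine map
\[
(x,y)\mapsto\big(u+\theta_cx,\ \ell_c(u+\theta_cx)+\eps y\big).
\]
This is again a nest in strictly convex position and, as $\eps\to0$, it shrinks to the point $(x_c,\ell_c(x_c))$. The lines of its chords are
\[
\lambda_{c,m}(x)=-x^2-\eps a_m-(x-u)\Big(v+\frac{\eps b_m}{\theta_c}-x\Big).
\]
We call the points of $\lambda_{c,m}$ over $u$ and over $v+\eps b_m/\theta_c$ its \emph{entry point} and \emph{exit point}. Using (S2), we can read off three exact coincidences from this formula:
\begin{itemize}
\item the entry point $(u,-u^2-\eps a_m)$ depends only on $u$ and $m$,
\item the exit point depends only on $v$ and $m$,
\item the slope $-(u+v)-\eps b_m/\theta_c$ depends only on $u+v$ and $m$.
\end{itemize}
So the $KMQ$ lines have at most $MQ$ entry points, $MQ$ exit points and $MQ$ slopes.

Next, we pass a strictly concave curve through the exit points. By (S1) and (S3), we can choose $0<\rho<1/2$, independently of $\eps$, so that the intervals $[u-\rho,u+\rho]$ with $u\in U$ are disjoint from each other, from all points $x_c$ and from all intervals $[v-\theta_c,v]$. The exit points belonging to a given $v$ have horizontal spacings of order $\eps$ and satisfy
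\[
y=-x^2-2\eps+\theta_c(x-v)+O(\eps^3).
\]
They are therefore in strictly concave position and the segments between them have slope $-2v+\theta_c+O(\eps)$.

Take all the exit points and the arcs of $y=-x^2$ over the intervals $[u-\rho,u+\rho]$, and join them from left to right by segments. A segment whose ends tend to the points of the parabola over $p<p'$ has slope tending to $-(p+p')$, which is strictly between $-2p'$ and $-2p$. When $p'=v\in V$, we have $p<v-\theta_c$ by (S3) and the choice of $\rho$, so this slope also exceeds $-2v+\theta_c$. For small $\eps$, our curve is thus concave, with a corner wherever a segment meets another piece. Bending each segment slightly and extending the curve at both ends, we get a strictly concave function $g$ whose graph contains the arcs and all the exit points.

For $u\in U$, let $\mu_u$ be the line of slope $-2u-\rho/2$ through $(u,-u^2-3\eps)$. It crosses the graph of $g$ over
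\[
u-(6+o(1))\eps/\rho\qquad\text{and}\qquad u+\rho/2+o(1).
\]
For $c=(u,v)$, the line $\lambda_{c,m}$ crosses this graph over $u-(a_m+o(1))\eps/(v-u)$ and at its exit point. Let
\[
S_u=\{(x,y):x\leq u,\ \mu_u(x)\leq y\leq g(x)\}
\]
and let $S_c$ consist of the points with $y\leq g(x)$ that lie in or vertically above the convex hull of $Z_c$. We fix $\eps$ so small that the following hold.
\begin{enumerate}
\item[(a)] The nests $Z_c$ and the entry points lie strictly below the graph of $g$. The compact sets $S_u$ and $S_c$ have pairwise disjoint projections to the $x$-axis.
\item[(b)] Of these sets, $\mu_u$ meets only $S_u$ and, for $c=(u,v)$, the line $\lambda_{c,m}$ meets only $S_u$ and $S_c$.
\item[(c)] For $c=(u,v)$, the line $\lambda_{c,m}$ has smaller slope than $\mu_u$ and its entry point is above $\mu_u$. Its left crossing with the graph of $g$ is to the right of that of $\mu_u$.
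\end{enumerate}
For (a), note that each point of $Z_c$ lies on some $\lambda_{c,m}$ strictly between its two crossings, that $S_u$ shrinks to $(u,-u^2)$ and that, by (S1), the $x_c$ are distinct and outside $U$. For (b), the line $\mu_u$ is above the graph of $g$ outside $[u-\rho,u+\rho]$, while $\ell_c$ avoids $(u',-u'^2)$ for all $u'\in U\setminus\{u\}$. Moreover, if $c'\neq c$, then near $x_{c'}$ the line $\lambda_{c,m}$ is above the graph of $g$ when $x_{c'}\notin[u,v]$ and, by (S1), below $Z_{c'}$ when $x_{c'}\in[u,v]$. Finally, (c) follows from $a_m<2$ and $v-u>\rho$.

By compactness, we may also fix closed neighbourhoods $S_u^+$ and $S_c^+$ of these sets that still have disjoint projections and satisfy (b). All these sets and crossings lie over $(-1,2)$, and we keep only the part of $g$ over $[-1,2]$.

\bigskip
\noindent\textbf{Step 2:} Moving into position.
\medskip

\noindent
The final band will follow the curve $\Gamma$ in Figure~\ref{fig:frame}. This is the polygonal path through
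\[
A_1=(-5,0),\quad A_2=(2,0),\quad A_3=(3,-1),\quad A_4=(5,1),\quad A_5=(6,3),\quad A_6=(10,5),
\]
continued to infinity in both directions along the line $y=(x+5)/3$ through $A_1$ and $A_6$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.6]
\draw[dashed] (2,0)--(6.5,0);
\draw[dashed] (5,1)--(9.3,5.3);
\draw[dashed] (6,3)--(-2.4,-1.2);
\draw[dotted] (-5,0)--(10,5);
\draw[very thick] (-8,-1)--(-5,0)--(2,0)--(3,-1)--(5,1)--(6,3)--(10,5)--(13,6);
\fill (0,0) circle (4pt);
\fill (4,0) circle (4pt);
\fill (8,4) circle (4pt);
\node[above left] at (-5,0) {$A_1$};
\node[above] at (2.2,0) {$A_2$};
\node[below] at (3,-1) {$A_3$};
\node[right] at (5.1,0.8) {$A_4$};
\node[left] at (5.9,3.1) {$A_5$};
\node[below right] at (10,5) {$A_6$};
\end{tikzpicture}
\caption{The curve $\Gamma$. The bounded edges of $B_1$, $B_2$ and $B_3$ will lie near $A_1A_2$, $A_3A_4$ and $A_5A_6$. The line of each of these segments crosses the next segment in cyclic order, at $(4,0)$, $(8,4)$ and $(0,0)$.}
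\label{fig:frame}
\end{figure}

Let $\delta>0$ be small. We say that a point is \emph{near} a set if its distance from the set tends to $0$ with $\delta$, and that a line is near another if the differences between their slopes and between their intercepts tend to $0$. Let $\cJ_1$ and $\cJ_2$ be ladders parallel to and near $y=2-x$ and $y=2x-9$, the lines $A_2A_3$ and $A_4A_5$. Let $\cJ_0$ consist of $k$ distinct lines through $(1,2)$, all near $y=(x+5)/3$. We list $\cJ_0$ by decreasing slope when using it on the left and by increasing slope when using it on the right, so that it is ordered in both places.

Apply the projective map
\[
\Phi(x,y)=\frac{(4\delta x+\delta^2y,\ \delta^2y)}{1+\delta x}
\]
to everything built in Step 1, keeping the same names for the images. This map takes vertical lines to lines of slope $1$ and the line at infinity to $y=x-4$. Hence, the $M$ entry points belonging to $u$ now lie on a line $\nu_u$ of slope $1$, and \emph{the lines $\lambda_{c,m}$ meet $y=x-4$ in at most $MQ$ points}.

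To see the effect of $\Phi$ on the rest of the picture, write it as the map
\[
(x,y)\mapsto\frac{(x+\delta y/4,\ y)}{1+\delta x},
\]
which tends to the identity, followed by the scaling $(x,y)\mapsto(4\delta x,\delta^2y)$. For small $\delta$, it follows that (a), (b) and (c) persist, also for the neighbourhoods $S^+_u$ and $S_c^+$, and that each $Z_c$ is still a nest in strictly convex position. The neighbourhoods and the graph of $g$ lie in a box $|x|=O(\delta)$, $|y|=O(\delta^2)$, and the projections of different neighbourhoods are $\Omega(\delta)$ apart. The lines $\lambda_{c,m}$ and $\mu_u$ have slope $O(\delta)$. The graph of $g$ is still strictly concave and its slopes are $O(\delta)$. We extend it to all of $\RR$ with these two properties and take it as our roof.

We will also use the fact that a line through the box whose slope is at least $1/4$ in absolute value crosses the box within horizontal distance $O(\delta^2)$. In the coordinates of Step 1, such a line becomes vertical as $\delta\to0$.

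\bigskip
\noindent\textbf{Step 3:} Building $B_1$.
\medskip

\noindent
Complete each $Z_c$ to a cup using parallel ladders of slopes $-10$ and $10$. This is a pit and, by the last remark, its body lies in $S_c^+$.

For each $u\in U$, apply Lemma~\ref{lem:gate} to the entry points on $\nu_u$. For the left ladder $\Lambda_u$, use lines parallel and very close to $\mu_u$. For the right ladder, use lines of slope $2$ that cross $\nu_u$ between the highest entry point and the roof. Provided $\Lambda_u$ is close enough to $\mu_u$ and $\eta<1/10$ is small enough, both in terms of $\delta$, the resulting gate $G_u$ is a pit whose body lies in $S_u^+$, and (b) and (c) hold with any line of $\Lambda_u$ in place of $\mu_u$.

Let $c=(u,v)$. By (c), the line $\lambda_{c,m}$ is above the strip spanned by $\Lambda_u$ everywhere to the left of its entry point. So, by Lemma~\ref{lem:gate}(4), it meets $[G_u]$ only at its entry point, which is a joint. It also follows from (c) that its left crossing with the roof lies over the interior of the mouth of $G_u$.

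We now check the hypotheses of Lemma~\ref{lem:roof} for these pits, with $\cJ_0$ as the left end and $\cJ_1$ as the right end. The ends cross the roof near $A_1$ and $A_2$, so all mouths are disjoint. The lines of an end are above the roof outside its mouth. The lines of the pits are of two kinds.
\begin{itemize}
\item The lines $\lambda_{c,m}$ and the lines of the $\Lambda_u$ are above the roof outside the box, so they miss the bodies of the ends. By (b) and the previous paragraph, they meet the bodies of other pits only in joints.
\item Every other line has slope at least $3/4$ or at most $-10$, and we call it \emph{steep}. It passes through the body of its own pit and leaves the box within horizontal distance $O(\delta^2)$, so it misses the bodies of the other pits. It also misses those of the ends, which run from near $A_1$ with slope near $1/3$ and from near $A_2$ with slope $-1$.
\end{itemize}
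Lemma~\ref{lem:roof} therefore gives a clean band $B_1$, all of whose vertices are near $A_1A_2$.

The lines $\lambda_{c,m}$ contribute only their exit points to the number $e$ in that lemma. Every remaining line contributes at most two points. There are $2k$ such lines in the ends, $2k$ in each of the $KQ$ cups and $O(T^2M)$ in each of at most $Q$ gates. Hence,
\[
e=O(MQ+kKQ+T^2MQ)=O(KT^3Q)
\]
and $B_1$ uses $O(KT^4Q)$ chords of the roof. Call the lines of these chords, the lines $\lambda_{c,m}$ and the lines of the $\Lambda_u$ \emph{flat}. They are all near the $x$-axis, so the set $P$ of points where they meet $y=x-4$ is near $(4,0)$, and
\[
|P|\leq O(KT^4Q)+MQ+kQ=O(KT^4Q).
\]

Each cup has $K$ joints other than its first and last. We call these $K^2Q$ joints of $B_1$ \emph{targets}. Any two targets are $\Omega(\delta)$ apart horizontally and $O(\delta^2)$ apart vertically, so the line through them is near the $x$-axis.

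\medskip
\noindent\textbf{Claim.} \emph{A line through a target with slope near $1/2$ meets $[B_1]$ only at that target.}

\begin{proof}
Between the first and last joints of the relevant cup, all functions of $B_1$ pass through the target and have slopes $O(\delta)$, so there is no other intersection there. These two joints are at horizontal distance $\Omega(\delta)$ from the target, so beyond them the line satisfies $|y|=\Omega(\delta+|x|)$. On the other hand, all bounded edges of $B_1$ satisfy $|y|=O(\delta^2+\delta|x|)$, as those that leave the box have slope $O(\delta)$. The line thus passes below the bounded edges on the left and above those on the right. Being near $y=x/2$, it also passes below the left rays and above the right rays.
\end{proof}

\noindent\textbf{Step 4:} Building $B_2$ and $B_3$.
\medskip

\noindent
Let $B_2$ be the gate at $P$ given by Lemma~\ref{lem:gate} for the line $y=x-4$, the ladders $\cJ_1$ and $\cJ_2$ and $\eta=\delta$. Its vertices are near $A_3A_4$ and it has $O(KT^6Q)$ edges. Let $\cF$ be the set of its lines with slope within $\delta$ of $1$, all of which are near $y=x-4$. We choose $C_0$ large enough that
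\begin{equation}\label{eq:surplus}
(|\cF|+3)T\leq C_0KT^7Q=K^2Q.
\end{equation}

List the targets from right to left as $t_1,\dots,t_{K^2Q}$. A point $z$ near $A_5A_6$ is to the right of all the targets and above every line through two of them. Therefore,
\begin{equation}\label{eq:order}
\text{the slope of the line $t_jz$ is near $1/2$ and is strictly decreasing in $j$.}
\end{equation}
We will construct a nest $z_1,\dots,z_{N'-1}$ near $A_5A_6$ in which the line of the chord with label $j$ passes through $t_j$. The number of steps below is bounded independently of $\delta$, so all the points we construct stay near $A_5A_6$.

Put $H=T/2$ and let $z_H$ be the point where the first line of $\cJ_2$ meets $y=x/2$. Given $z_{jH}$, move to the right along the line through $z_{jH}$ and $t_{(2j+1)H}$ until we next meet a line of $\cF$ or the first line of $\cJ_0$, and call this point $z_{(j+1)H}$. Stop on reaching $\cJ_0$, which happens near $A_6$. Each line of $\cF$ has larger slope than this path and is crossed exactly once, near $(8,4)$. The resulting points form a set $X_1$ of size at most $|\cF|+2$ that meets every line of $\cF$. With $N'=(|X_1|+1)H$, all labels are less than $2N'\leq(|\cF|+3)T$, so \eqref{eq:surplus} guarantees that we never run out of targets.

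Suppose now that $X_{i-1}$ has been constructed for some $2\leq i\leq k$, and let $d=2^{k-i}$. For each odd multiple $a$ of $d$ with $d<a<N'-d$, let $z_a$ be the intersection of the lines
\[
z_{a-d}\,t_{2a-d}\qquad\text{and}\qquad z_{a+d}\,t_{2a+d}.
\]
The line $z_{a-d}z_{a+d}$ passes through $t_{2a}$. By \eqref{eq:order}, its slope is strictly between those of the two lines above, so $z_a$ lies horizontally between $z_{a-d}$ and $z_{a+d}$. For $a=d$, we use the $i$th line of $\cJ_2$ in place of the first line. It passes above $z_{2d}$ and has slope $2$, so $z_d$ is to the left of $z_{2d}$. For $a=N'-d$, we use the $i$th line of $\cJ_0$ in place of the second line. It passes above $z_{N'-2d}$ and has slope near $1/3$, so $z_{N'-d}$ is to the right of $z_{N'-2d}$. This defines $X_i$.

The two chords of $X_k$ at $z_a$ point to $t_{2a-1}$ and $t_{2a+1}$, so \eqref{eq:order} shows that the nest is in strictly concave position. By Lemma~\ref{lem:cap}, it forms a cap $B_3$ with the ladders $\cJ_2$ and $\cJ_0$.

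\bigskip
\noindent\textbf{Step 5:} Closing up.
\medskip

\noindent
Let $B$ agree with $B_1$ for $x\leq5/2$, with $B_2$ for $5/2\leq x\leq11/2$ and with $B_3$ for $x\geq11/2$. We call the corresponding parts of $[B]$ the first, second and third parts. Consecutive parts follow the same ladder where they meet, so $B$ is a band. Over any fixed bounded interval, $[B]$ is near $\Gamma$, and its rays lie on $\cJ_0$.

Since each $B_i$ is clean, to show that $B$ is clean we need only compare the lines of each $B_i$ with the other two parts.
\begin{itemize}
\item A line of $\cJ_0$, $\cJ_1$ or $\cJ_2$ is a line of two of the $B_i$. It misses the remaining part, passing above it in the case of $\cJ_0$ and below it otherwise.
\item A flat line of $B_1$ passes below the third part. It meets the strip spanned by $\cJ_1$ only near $A_2$, so, by Lemma~\ref{lem:gate}(4), it meets the second part only at a joint in $P$.
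\item A steep line of $B_1$ passes near the origin with slope at least $3/4$ or at most $-10$, so it misses the second and third parts.
\item A line of $\cF$ passes below the first part. It can meet the third part only near $(8,4)$, where it passes through a joint and all edges have slope near $1/2$. So that joint is the only intersection.
\item Any other line of $B_2$ passes near $A_3A_4$ and has slope more than $1/\delta$ in absolute value, so it misses the first and third parts.
\item The line of a chord of $B_3$ is near $y=x/2$, so it passes above the second part. By the claim, it meets the first part only at a target.
\end{itemize}
Thus, $B$ is clean. Each line of $\cJ_0$ contains a left ray and a right ray of $B$, these lines have distinct slopes and no other line in the list has slope near $1/3$. So Lemma~\ref{lem:balance} applies. The number of edges is
\[
E=O(KMQ+KT^7Q)=K^{O(K)}.
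\]
Since $K=C_02^{7k}$, we have $E+E^2\leq2^{O(k2^{7k})}$, which completes the proof of Theorem~\ref{thm:dual}.

\section{Concluding remarks}

Our argument gives imbalance at least $(1/7-o(1))\log_2\log_2n$. We have not tried to optimise the constant, and it would be interesting to know whether lines and pseudolines have the same leading constant.

Theorem~\ref{thm:main} also settles the order of the error term in a second problem discussed in~\cite{CL25,P03}. Let $f(k)$ be the largest size of a non-collinear planar set in which no line through two points has at least $k$ points on each side. Pinchasi~\cite{P03} proved that $f(k)\leq2k+O(\log\log k)$. In an $h$-unbalanced set of $2k+h$ points, every line through two points has at most $k-1$ points on its smaller side. Theorem~\ref{thm:main} supplies such a set with $h=\Omega(\log\log k)$, so
\[
f(k)=2k+\Theta(\log\log k).
\]

The lower bound extends to hyperplanes in any fixed dimension. Suppose that $P$ affinely spans $\RR^d$ and that every hyperplane spanned by points of $P$ has imbalance at least $2k$. Fix $p\in P$ and add the points $(p,1),\dots,(p,k)$ to $P\times\{0\}$. The hyperplane $\RR^d\times\{0\}$ has imbalance $k$. Any other hyperplane spanned by the new set is spanned by one added point together with points of $P\times\{0\}$. It therefore cuts $\RR^d\times\{0\}$ in a hyperplane spanned by such points and has imbalance at least $2k-k$. By induction, for each $d\geq2$ there is $c_d>0$ such that, for all large $n$, some set of $n$ points spanning $\RR^d$ has imbalance at least $c_d\log\log n$ on every hyperplane that it spans. This says nothing about planes in $\RR^3$ that are only required to contain two of the points, and we leave open the question of Conlon and Lim about such planes.

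\end{document}
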